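\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\theoremstyle{plain}
\newtheorem{thm}{THEOREM}[section]
\newtheorem{prop}{PROPOSITION}[section]
\newtheorem{lem}{LEMMA}[section]
\theoremstyle{definition}
\newtheorem{assum}{ASSUMPTION}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\F}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\sT}{\mathsf T}
\newcommand{\Id}{\mathrm I_d}
\newcommand{\eps}{\varepsilon}
\newcommand{\Eb}{\overline E}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\toP}{\overset{p}{\longrightarrow}}
\newcommand{\toD}{\overset{d}{\longrightarrow}}

\begin{document}
\title{Efficient estimation for conditional moment models with stationary ergodic data}
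\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Song, Jiang and Zhu estimate conditional moment models by minimizing the martingale difference divergence (MDD). They prove asymptotic normality for stationary ergodic data when the moment function is smooth and the errors are martingale differences. Their estimator is in general inefficient. We construct a two-step MDD-based estimator whose asymptotic variance is Hansen's efficiency bound, the greatest lower bound over all instruments formed from the infinite past. No mixing or Markov condition is needed, and an optimal instrument need not exist. The model may have intercepts, a discontinuous moment function, and multiperiod errors with conditional heteroskedasticity of unknown form. We use moments of an arbitrary order $r>2$, and we show that this range is sharp. Already in an i.i.d.\ location model, every estimator that attains the bound whenever $r>2$ fails to be $\sqrt n$-consistent for some law with finite variance.
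\end{abstract}

\section{Introduction}\label{sec1}

Many time series models specify a parameter $\theta_0\in\Theta\subset\R^d$ only through a restriction
\begin{equation}\label{model}
E(h(Z_t,\theta_0)\mid\F_t)=0\ \text{ almost surely (a.s.)},\qquad \F_t=\sigma(X_s,\,s\le t),
\end{equation}
where $h$ is a known $\R^l$-valued function and $X_t\in\R^q$ collects the conditioning variables. We suppose that $Z_t$ enters the information set after $J$ periods. For $J=1$ the errors $\eps_t=h(Z_t,\theta_0)$ are martingale differences. For $J>1$, as in multi-step forecasting, they may be serially correlated. Each $\F_t$-measurable matrix of instrumental variables (IVs) yields a moment estimator of $\theta_0$. The greatest lower bound $V_*$ of the resulting asymptotic variances was characterized by \citet{H85} and \citet{HHO}. For independent and identically distributed (i.i.d.) data, it is the semiparametric efficiency bound of \citet{C87}.

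For i.i.d.\ data the bound is attained by \citet{R87}, \citet{N90}, \citet{DIN}, \citet{KTA}, \citet{LP} and \citet{BK}, and by \citet{CP} for non-smooth $h$. The recent kernel estimator of \citet{LLS} has an efficient update as well; it assumes i.i.d.\ data, a twice differentiable $h$ and fourth moments. The results we know for dependent data restrict either the dynamics or the IVs. \citet{W96} and \citet{CF} treat Markov processes. \citet{CLW}, who also allow unknown functions, assume a finite-order Markov property, geometric $\beta$-mixing, and a conditional variance bounded away from zero and infinity. \citet{K02} and \citet{WWA} use all lags, but in linear models and with IVs that are linear in those lags. When $J>1$ and the errors are conditionally heteroskedastic, the optimal IV solves a nonlinear stochastic system that generally has no explicit solution \citep{A03}; see \citet{A07} for a survey.

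A second line of work gives up efficiency in exchange for weak assumptions. Following \citet{DL}, it minimizes a weighted norm of a continuum of unconditional moments. \citet{SJZ}, henceforth SJZ, take this norm to be the martingale difference divergence (MDD) of \citet{SZ}. They obtain asymptotic normality for stationary ergodic data with $J=1$, assuming that $h$ is twice continuously differentiable and that $X_t$ and $\partial h/\partial\theta$ have fourth moments. They leave efficient estimation and non-smooth $h$ as open problems.

This paper settles both problems without adding any assumption on the dependence. We construct an estimator $\widetilde\theta_n$ such that
\[
\sqrt n(\widetilde\theta_n-\theta_0)\toD N(0,V_*)
\]
for stationary ergodic data and every finite $J$, together with a consistent estimator of $V_*$. Apart from identification, we need moments of some order $r>2$ and differentiability in $\theta$, either of $h$ or, with a H\"older remainder, of its conditional mean. The conditional moments may be arbitrary measurable functions of the infinite past. The conditional variance may be singular, and so may $V_*$. The block length and the penalty in the procedure are fixed functions of $n$.

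Since $V_*$ is defined by second moments, one would like to have the same theorem with $r=2$. We prove that no estimator achieves this.

Ergodicity supplies no rate of convergence, so the usual analysis of an estimated optimal IV is unavailable. We instead divide the sample into blocks and fit the IV of each block by a ridge regression on the earlier blocks. A pathwise regret inequality shows that the fitted IVs do on average as well as any fixed IV. An averaging argument shows that they cannot do better than the best stationary IVs. The parallelogram law then identifies the limit. Several ingredients are borrowed. The regret inequality is standard in online learning \citep{KV,CBL}, and regret bounds are combined with the ergodic theorem in universal prediction \citep{GO}. Predictors of conditional moments serve as weights in \citet{W96}. Regularized Hilbert space IVs appear in \citet{CF} and \citet{BK}. The discretized one-step construction is Le Cam's \citep[Section 5.7]{vdV}.

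Section \ref{sec2} gives a $\sqrt n$-consistent MDD-based estimator. Section \ref{sec3} gives the two-step procedure and the main theorem. Section \ref{sec4} shows that the moment condition is sharp, and Section \ref{sec5} concludes. All proofs are in the Appendix.

\section{The MDD-based Estimator and its Asymptotics}\label{sec2}

\subsection{The MDD-based Estimator}

We write $\|\cdot\|$ for Euclidean, Frobenius and Hilbert space norms. Let $g=\lceil\log n\rceil$. For $p\ge1$, let $U_{tp}=x/(1+\|x\|)$, where $x$ stacks $X_t,\dots,X_{t-p+1}$. Define
\begin{equation}\label{kernel}
\kappa_{ts}=\sum_{p=1}^{g}4^{-p}\big(1+\|U_{tp}\|+\|U_{sp}\|-\|U_{tp}-U_{sp}\|\big).
\end{equation}
With $h_t(\theta)=h(Z_t,\theta)$ and $\Theta_n=\Theta\cap n^{-1/2}\mathbb Z^d$, our first estimator is
\begin{equation}\label{pilot}
\widehat\theta_n\in\mathop{\arg\min}_{\theta\in\Theta_n}\ \frac1{n^2}\sum_{t,s=g+1}^n\kappa_{ts}\,h_t(\theta)^\top h_s(\theta).
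\end{equation}
If $h_t(\theta)$ were centered at its sample mean, only the distances $\|U_{tp}-U_{sp}\|$ would contribute, and the criterion would be a weighted sum of sample MDDs. The other terms in \eqref{kernel} identify intercepts.

The kernel \eqref{kernel} is an inner product, as is well known for distance kernels \citep{SSGF}. On $\R^j$, let $w_*(s)=c_j^{-1}\|s\|^{-1-j}$ be the MDD weighting function, normalized so that $\|x\|=\int(1-\cos\langle s,x\rangle)w_*(s)ds$ \citep{SRB}. Put $\HH_p=\R\oplus L^2(w_*)\oplus L^2(w_*)$ with $j=pq$, and $\HH=\bigoplus_{p\ge1}\HH_p$. Let $\phi_t\in\HH$ have $p$th component
\[
2^{-p}\big(1,\ 1-\cos\langle\cdot,U_{tp}\rangle,\ \sin\langle\cdot,U_{tp}\rangle\big)
\]
for $p\le g$, and zero for $p>g$. Then $\kappa_{ts}=\langle\phi_t,\phi_s\rangle$ and $\|\phi_t\|\le1$.

\subsection{Asymptotic Properties}

Let $m_t(\theta)=E(h_t(\theta)\mid\F_t)$, computed from a regular conditional distribution. We call a process \emph{stationary adapted} if it equals $f(X_t,X_{t-1},\dots)$ for a fixed measurable $f$.

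\begin{assum}\label{a1}
$(X_t,Z_t)_{t\in\mathbb Z}$ is strictly stationary and ergodic, and $Z_t$ is $\F_{t+J}$-measurable for some integer $J\ge1$.
\end{assum}

\begin{assum}\label{a2}
$\Theta$ is compact with $\theta_0$ in its interior, and $m_t(\theta)=0$ a.s.\ if and only if $\theta=\theta_0$.
\end{assum}

\begin{assum}\label{a3}
For some $r>2$ and some $H_t=H(Z_t)$ with $EH_t^r<\infty$, we have $\sup_\theta\|h_t(\theta)\|\le H_t$. In addition, one of the following holds.
\begin{itemize}
\item[(S)] $h(z,\cdot)$ is continuous on $\Theta$ and continuously differentiable in its interior, and $\dot h_t(\theta)=\partial h_t(\theta)/\partial\theta^\top$ satisfies $\sup_\theta\|\dot h_t(\theta)\|\le H_t$. In this case we put $D_t=E(\dot h_t(\theta_0)\mid\F_t)$.
\item[(N)] $m_t(\cdot)$ is a.s.\ continuous. There are constants $\delta,C>0$ and stationary adapted $D_t,M_t$, with $\|D_t\|\le M_t$ and $EM_t^r<\infty$, such that for all $\theta\in\Theta$,
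\[
\|m_t(\theta)-D_t(\theta-\theta_0)\|\le M_t\|\theta-\theta_0\|^{1+\delta},\qquad E\|h_t(\theta)-\eps_t\|^2\le C\|\theta-\theta_0\|^\delta .
\]
\end{itemize}
\end{assum}

\begin{assum}\label{a4}
If $v\in\R^d$ and $D_tv=0$ a.s., then $v=0$.
\end{assum}

Case (N) allows a discontinuous $h$ and involves no entropy condition. For example, take the IV quantile model $h_t(\theta)=\tau-\mathrm I(Z_{1t}\le\theta^\top Z_{2t})$. Then (N) holds, with $r-2$ and $\delta$ small, if $Z_{2t}$ has a moment of order above two and the conditional density of $Z_{1t}$ given $(\F_t,Z_{2t})$ is uniformly bounded and uniformly H\"older continuous.

To compare with SJZ, who observe a vector $Y_t$ containing $X_t$ and $Z_t$, take $(X_t,Y_{t-1})$ as our conditioning vector. Then $J=1$. For convex $\Theta$, their Assumptions 2.1--2.5 and the nonsingularity of their matrix $\Omega$ imply ours in case (S), subject to two points.

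First, SJZ list no moment condition on $\eps_t$, although their variance formula involves its second moments. We need $E\|\eps_t\|^r<\infty$ for some $r>2$, and Section \ref{sec4} shows that second moments do not suffice.

Second, we read their martingale difference assumption as $E(\eps_t\mid X_t,Y_{t-1},Y_{t-2},\dots)=0$. Conditioning on $X_t$ and on the past separately is not enough for their own theorem. Indeed, let $X_t$ be i.i.d.\ symmetric signs and $Z_{1t}=\theta_0X_t+X_t\zeta_t$, where $\zeta_t$ is an independent centered Gaussian AR(1) process. Both separate restrictions hold. Their estimator is then the least squares slope, whose asymptotic variance is the long-run variance of $\zeta_t$, while their formula gives $E\zeta_t^2$.

\begin{thm}\label{thm1}
Suppose Assumptions \ref{a1}--\ref{a4} hold. Then $\sqrt n(\widehat\theta_n-\theta_0)=O_p(1)$.
\end{thm}

\section{The Two-step Estimation Procedure}\label{sec3}

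\subsection{The Efficiency Bound}

Let $\cA$ be the linear space of stationary adapted $l\times d$ matrices $A=(A_t)$ with $E\|A_t^\top\eps_t\|^2<\infty$ and $E\|A_t^\top D_t\|<\infty$. For $A,A'\in\cA$, put
\[
\Gamma(A)=E(A_0^\top D_0),\qquad\Sigma(A,A')=\sum_{|j|<J}E(A_0^\top\eps_0\eps_j^\top A_j'),\qquad\Sigma(A)=\Sigma(A,A).
\]
Thus $\Sigma(A)$ is the long-run variance of $A_t^\top\eps_t$. If $\Gamma(A)$ is nonsingular, the asymptotic variance associated with the IV $A$ is
\[
V(A)=\Gamma(A)^{-1}\Sigma(A)\Gamma(A)^{-\top}.
\]
The next proposition is essentially due to \citet{H85}. We include a proof because its construction is used later.

\begin{prop}\label{prop1}
Suppose Assumptions \ref{a1}--\ref{a4} hold. There is a unique matrix $V_*$ that is a limit of matrices $V(A)$ and for which every $V(A)-V_*$ is positive semidefinite. If $J=1$, $\Lambda_t=E(\eps_t\eps_t^\top\mid\F_t)$ is a.s.\ nonsingular, and $\mathcal I=E(D_t^\top\Lambda_t^{-1}D_t)$ is finite, then $V_*=\mathcal I^{-1}$, attained by $A_t=\Lambda_t^{-1}D_t\mathcal I^{-1}$.
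\end{prop}

The proof shows that $V_*$ is approached along any minimizing sequence of
\begin{equation}\label{Q}
Q(A)=\tr\Sigma(A)+\|\Gamma(A)-\Id\|^2 .
\end{equation}
The second step minimizes a sample version of $Q$.

\subsection{The Two-step Estimator}

Let $N=\lfloor\sqrt n\rfloor$, $B=N-g$ and $\lambda=N/\log n$. We use $N$ blocks of length $B$, separated by gaps of length $g$:
\[
\cT_b=\{(b-1)N+g+1,\dots,bN\},\qquad b=1,\dots,N.
\]
In case (S), put
\[
\widehat D_t=\dot h_t(\widehat\theta_n),\qquad\rho_b=\frac1B\sum_{t\in\cT_b}\ \sup_{\|\theta-\widehat\theta_n\|\le B^{-1/2}}\|\dot h_t(\theta)-\widehat D_t\|.
\]
In case (N), put $\rho_b=0$ and let the $j$th column of $\widehat D_t$ be $B^{1/2}[h_t(\widehat\theta_n+B^{-1/2}\iota_j)-h_t(\widehat\theta_n)]$, where $\iota_j$ is the $j$th unit vector.

An array $W=(W_{ij})\in\HH^{l\times d}$ defines the IV $A_t(W)=(\langle W_{ij},\phi_t\rangle)_{ij}$, and $\|A_t(W)\|\le\|W\|$. Define
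\begin{gather*}
\xi_b(W)=\frac1{\sqrt B}\sum_{t\in\cT_b}A_t(W)^\top h_t(\widehat\theta_n),\qquad\Gamma_b(W)=\frac1B\sum_{t\in\cT_b}A_t(W)^\top\widehat D_t,\\
\cL_b(W)=\|\xi_b(W)\|^2+\|\Gamma_b(W)-\Id\|^2+\rho_b\|W\|^2.
\end{gather*}
The IV used in block $b$ is $A_t(W_b)$, where
\begin{equation}\label{ridge}
W_b=\mathop{\arg\min}_{W}\Big\{\lambda\|W\|^2+\sum_{b'<b}\cL_{b'}(W)\Big\}.
\end{equation}
Each column of $W_b$ solves a ridge regression with $(b-1)(d+1)$ observations. Hence $A_t(W_b)$ is computed from the numbers $\kappa_{ts}$ by solving a finite linear system. Finally, let
\[
\widehat\Gamma=\frac1N\sum_{b=1}^N\Gamma_b(W_b),\qquad\widehat\Sigma=\frac1N\sum_{b=1}^N\xi_b(W_b)\xi_b(W_b)^\top,
\]
and
\begin{equation}\label{est}
\widetilde\theta_n=\widehat\theta_n-\widehat\Gamma^{-1}\frac1{NB}\sum_{b=1}^N\sum_{t\in\cT_b}A_t(W_b)^\top h_t(\widehat\theta_n).
\end{equation}
These quantities are well defined with probability tending to one. Otherwise we set $\widetilde\theta_n=\widehat\theta_n$.

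\subsection{Asymptotic Properties}

\begin{thm}\label{thm2}
Suppose Assumptions \ref{a1}--\ref{a4} hold. Let $\widehat\theta_n$ be \eqref{pilot}, or any other $\sqrt n$-consistent estimator with values in $\Theta_n$. Then
\[
\sqrt n(\widetilde\theta_n-\theta_0)\toD N(0,V_*)\quad\text{and}\quad\widehat\Gamma^{-1}\widehat\Sigma\widehat\Gamma^{-\top}\toP V_*\quad\text{as }n\to\infty.
\]
If there is an optimal IV, that is, an $A^o\in\cA$ with $\Gamma(A^o)=\Id$ and $\Sigma(A^o)=V_*$, then also
\begin{equation}\label{linear}
\sqrt n(\widetilde\theta_n-\theta_0)=-\frac1{\sqrt n}\sum_{t=1}^nA_t^{o\top}\eps_t+o_p(1).
\end{equation}
\end{thm}

In the notation of SJZ, the variance in their Theorem 2.2 is $V(A)$ for $A_t=u(X_t)-Eu(X_t)$, and the variance in their Theorem 3.1 is $V(A)$ for $A_t=-J_t^\top$. So $\widetilde\theta_n$ is asymptotically at least as precise as both of their estimators. The gain can be arbitrarily large. Let $Z_{1t}=\theta_0X_t+\sigma(X_t)\zeta_t$, with i.i.d.\ symmetric signs $X_t$ and independent i.i.d.\ standard normal $\zeta_t$. Their variance is the arithmetic mean of $\sigma^2(1)$ and $\sigma^2(-1)$, whereas $V_*$ is the harmonic mean.

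\section{Sharpness of the Moment Condition}\label{sec4}

Consider i.i.d.\ pairs $(G_t,Z_t)$, where $G_t\in\{0,1,2,\dots\}$ is a group label and $E(Z_t\mid G_t)=\theta_0\in(-1,1)$. This is model \eqref{model} with $h(z,\theta)=z-\theta$, $\Theta=[-1,1]$, $X_t=(G_t,Z_{t-1})$ and $J=1$. The bound is $V_*=1/E[1/\operatorname{Var}(Z_t\mid G_t)]$.

Let $\mathcal P$ be the set of such laws for which $G_t$ takes finitely many values and, within each group, $Z_t$ is a finite mixture of nondegenerate normal distributions. Every law in $\mathcal P$ satisfies Assumptions \ref{a1}--\ref{a4} for every $r$.

\begin{thm}\label{thm3}
Let $\check\theta_n$ be any estimator based on $(G_t,Z_t)_{t=1}^n$ such that $\sqrt n(\check\theta_n-\theta_0)\toD N(0,V_*)$ under every law in $\mathcal P$. Then there are an i.i.d.\ law with $E(Z_t\mid G_t)=\theta_0\in(-1,1)$ and $\operatorname{Var}(Z_t\mid G_t)=1$, and a sequence $n_k\to\infty$, such that
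\[
\sqrt{n_k}\,|\check\theta_{n_k}-\theta_0|\toP\infty .
\]
\end{thm}

This law satisfies Assumptions \ref{a1}--\ref{a4} with $r=2$, and the sample mean is efficient under it. Thus Theorem \ref{thm2} cannot be extended to $r=2$ by any choice of estimator, even for i.i.d.\ data whose conditional variance is bounded away from zero and infinity. The proof hides rare large observations in small groups, in the spirit of \citet{BS}. Other unattainable information bounds are given by \citet{RB}.

\section{Concluding Remarks}\label{sec5}

A two-step MDD-based estimator attains Hansen's bound for stationary ergodic data, for smooth and non-smooth moment functions, and for restrictions of any finite horizon. Moments of any order above two suffice, and second moments do not.

Two limitations remain. First, the results are asymptotic and pointwise in the law of the data. We have not studied finite-sample performance, and $N$, $g$ and $\lambda$ were chosen to keep the proof simple. Second, for general dependent data, efficiency here means optimality among all IVs. We do not prove a convolution theorem over all regular estimators. For unconditional restrictions under strong mixing, such a theorem was recently obtained by \citet{S26}.

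\appendix
\setcounter{section}{1}
\setcounter{equation}{0}
\section*{Appendix: Proofs}

The letters $C,c$ denote positive constants that may change from line to line, and $\|\cdot\|_a$ is the $L^a$ norm. We may assume $r\le4$ and $\delta\le1$. In case (S), put $\delta=1$ and $M_t=E(H_t\mid\F_t)$. We work on the two-sided sequence space with shift $\sT$.

For a vector or matrix $x$, let $\phi_t\otimes x$ be the array of the entries of $x$ multiplied by $\phi_t$. An element of $\HH$, or an array of such elements, is \emph{finite} if its components in $\HH_p$ vanish for all large $p$. For finite $w$, the variable $\langle w,\phi_t\rangle$ does not depend on $n$ once $n$ is large, and we always mean this value. It is bounded and stationary adapted.

Put $e_t(\theta)=h_t(\theta)-\eps_t-m_t(\theta)$. In both cases of Assumption \ref{a3}, $m_t$ is a.s.\ continuous on $\Theta$ and differentiable at $\theta_0$ with derivative $D_t$, and
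\begin{equation}\label{basic}
\|m_t(\theta)\|\le CM_t\|\theta-\theta_0\|,\qquad\|e_t(\theta)\|_2\le C\|\theta-\theta_0\|^{\delta/2},\qquad\|e_t(\theta)\|_r\le C.
\end{equation}
In case (N) this is immediate. In case (S) it follows from dominated convergence and the bound $\|h_t(\theta)-\eps_t\|\le CH_t\|\theta-\theta_0\|$, which holds near $\theta_0$ by the mean value inequality and elsewhere by the envelope.

The first two lemmas are used throughout.

\begin{lem}\label{L1}
Let $\eta_t$ take values in a separable Hilbert space, be $\F_{t+J}$-measurable, and satisfy $E(\eta_t\mid\F_t)=0$. For $2\le a\le4$ and any finite set $\cT$ of integers,
$\|\sum_{t\in\cT}\eta_t\|_a\le C|\cT|^{1/2}\max_{t\in\cT}\|\eta_t\|_a$.
\end{lem}

\noindent\textbf{Proof of Lemma \ref{L1}.}
On each residue class modulo $J$, the $\eta_t$ are martingale differences. On that class, the inequality of \citet{B91} gives $\|\sum\eta_t\|_a\le(a-1)\|(\sum\|\eta_t\|^2)^{1/2}\|_a\le(a-1)(\sum\|\eta_t\|_a^2)^{1/2}$. Add over the $J$ classes.\qed

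\begin{lem}\label{L2}
If $\zeta$ is integrable and $E(\zeta\langle w,\phi_0\rangle)=0$ for every finite $w\in\HH$, then $E(\zeta\mid\F_0)=0$.
\end{lem}

\noindent\textbf{Proof of Lemma \ref{L2}.}
Taking $w\in\HH_p$ gives $E\zeta=0$ and $E[\zeta\exp(\mathrm i\langle s,U_{0p}\rangle)]=0$ for almost every $s$, hence for all $s$ by continuity. By uniqueness of Fourier transforms, $E(\zeta\mid U_{0p})=0$. Since $\sigma(U_{0p})=\sigma(X_0,\dots,X_{1-p})$, the claim follows from martingale convergence as $p\to\infty$.\qed

\medskip
\noindent\textbf{Proof of Theorem \ref{thm1}.}
All sums over $t$ run from $g+1$ to $n$. The criterion in \eqref{pilot} equals $\|\mathcal G_n(\theta)\|^2$, where $\mathcal G_n(\theta)=n^{-1}\sum_t\phi_t\otimes h_t(\theta)$. By Lemma \ref{L1} and \eqref{basic}, $\sqrt n\|\mathcal G_n\|=O_p(1)$ at a point of $\Theta_n$ nearest to $\theta_0$. We bound $\|\mathcal G_n\|$ from below at the distant points.

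Let $\mathcal K$ be the closure of the set of pairs $(\theta,(\theta-\theta_0)/\|\theta-\theta_0\|)$ with $\theta\in\Theta\setminus\{\theta_0\}$. It is compact. On $\mathcal K$, define $\mu_t(\theta,v)=m_t(\theta)/\|\theta-\theta_0\|$ for $\theta\ne\theta_0$, and $\mu_t(\theta_0,v)=D_tv$. This function is a.s.\ continuous and bounded by $CM_t$. By Assumptions \ref{a2} and \ref{a4}, there is no point of $\mathcal K$ at which it vanishes a.s.

By Lemma \ref{L2} and compactness, there are $c_0>0$ and finitely many finite unit vectors $w^i\in\HH^l$ such that $\max_iE(a_{it}^\top\mu_t)\ge3c_0$ on $\mathcal K$, where $a_{it}=(\langle w^i_j,\phi_t\rangle)_{j\le l}$. The ergodic theorem in $C(\mathcal K)$ shows that, with probability tending to one,
\begin{equation}\label{drift}
\max_i\frac1n\sum_ta_{it}^\top m_t(\theta)\ge2c_0\|\theta-\theta_0\|\quad\text{for all }\theta\in\Theta.
\end{equation}
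Also, $\|\mathcal G_n(\theta)\|\ge\max_in^{-1}\sum_ta_{it}^\top h_t(\theta)$.

Let $\eta_t(\theta)$ be $h_t(\theta)\mathrm I(H_t\le\sqrt n)$ minus its conditional mean given $\F_t$. Since $E[H_t\mathrm I(H_t>\sqrt n)]=o(n^{-1/2})$,
\begin{equation}\label{trunc}
\sup_\theta n^{-1/2}\sum_t\|h_t(\theta)-m_t(\theta)-\eta_t(\theta)\|=o_p(1).
\end{equation}
The event $\mathcal E_n=\{\sum_tE(H_t^2\mid\F_t)\le n(1+EH_0^2)\}$ has probability tending to one. By the inequality of \citet{F75}, for martingale differences bounded by $b$, the probability that their sum exceeds $y$ in absolute value while their conditional variances sum to at most $v$ is at most $2\exp\{-y^2/(2v+2by)\}$. Apply this on each residue class modulo $J$, with $b=2\sqrt n$. Writing $x(\theta)=\sqrt n\|\theta-\theta_0\|$, we get for $x(\theta)\ge1$
\[
P\Big(\mathcal E_n,\ \max_i\Big|n^{-1/2}\sum_ta_{it}^\top\eta_t(\theta)\Big|>c_0x(\theta)\Big)\le Ce^{-cx(\theta)}.
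\]
At most $Cj^d$ points of $\Theta_n$ have $j\le x(\theta)<j+1$. Combine this with \eqref{drift} and \eqref{trunc}. For each integer $K\ge1$, with probability at least $1-C\sum_{j\ge K}j^de^{-cj}-o(1)$, every $\theta\in\Theta_n$ with $x(\theta)\ge K$ satisfies $\sqrt n\|\mathcal G_n(\theta)\|\ge c_0K-1$. Hence $\lim_{K\to\infty}\limsup_nP(x(\widehat\theta_n)\ge K)=0$.\qed

\medskip
\noindent\textbf{Proof of Proposition \ref{prop1}.}
Let $Q_*=\inf_{\cA}Q$, and let $A^k$ be any sequence with $Q(A^k)\to Q_*$. By the parallelogram law,
\[
\tr\Sigma(A^k-A^j)+\|\Gamma(A^k)-\Gamma(A^j)\|^2\le2Q(A^k)+2Q(A^j)-4Q_*\to0 .
\]
So $\Gamma(A^k)\to\Gamma_*$ and $\Sigma(A^j,A^k)\to\Sigma_*$ as $j,k\to\infty$, for some matrices $\Gamma_*$ and $\Sigma_*$. For $A\in\cA$ and a $d\times d$ matrix $F$, the coefficient of $2s$ in $Q(A^k+sAF)$ is
\[
\tr\big\{F^\top[\Sigma(A,A^k)+\Gamma(A)(\Gamma(A^k)-\Id)^\top]\big\}.
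\]
The coefficient of $s^2$ does not depend on $k$, and $Q\ge Q_*$. Hence the displayed quantity tends to zero, that is,
\begin{equation}\label{foc}
\Sigma(A,A^k)\to\Gamma(A)(\Id-\Gamma_*)^\top\quad\text{for all }A\in\cA.
\end{equation}
Taking $A=A^j$ and letting $j\to\infty$ gives $\Sigma_*=\Gamma_*(\Id-\Gamma_*)^\top$.

Suppose $v^\top\Gamma_*=0$. Then $v^\top\Sigma_*v=0$, so $\Sigma(A,A^k)v\to0$ by the Cauchy--Schwarz inequality. By \eqref{foc}, $\Gamma(A)v=0$ for all $A$. The choice $A_t=D_t/(1+\|D_t\|)$ gives $D_tv=0$ a.s., and so $v=0$. Thus $\Gamma_*$ is nonsingular. Put
\[
V_*=\lim_kV(A^k)=\Gamma_*^{-1}\Sigma_*\Gamma_*^{-\top}=(\Id-\Gamma_*)^\top\Gamma_*^{-\top}.
\]
Any $A$ with nonsingular $\Gamma(A)$ can be normalized to have $\Gamma(A)=\Id$ without changing $V(A)$. For such $A$, \eqref{foc} yields
\begin{equation}\label{pyth}
\Sigma(A-A^k\Gamma_*^{-\top})\to\Sigma(A)-V_*.
\end{equation}
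Hence $V(A)-V_*$ is positive semidefinite. Two matrices with the stated properties dominate each other, so $V_*$ is unique.

For the last assertion, $A^o_t=\Lambda_t^{-1}D_t\mathcal I^{-1}$ belongs to $\cA$ and has $\Gamma(A^o)=\Id$. If $\Gamma(A)=\Id$, then $\Sigma(A,A^o)=\mathcal I^{-1}$. So $\Sigma(A^o)=\mathcal I^{-1}$ and $\Sigma(A)-\mathcal I^{-1}=\Sigma(A-A^o)$ is positive semidefinite.\qed

\medskip
Theorem \ref{thm2} needs four more lemmas. The first shows that the kernel IVs are rich enough. The second shows that nonstationary IVs cannot improve on stationary ones. The third gives limit theorems for a fixed IV, and the fourth controls the effect of the first step. Define
\[
\xi_b^0(W)=\frac1{\sqrt B}\sum_{t\in\cT_b}A_t(W)^\top\eps_t,\qquad\Gamma_b^0(W)=\frac1B\sum_{t\in\cT_b}A_t(W)^\top D_t,\qquad\mathcal B_b=\F_{bN+g+1}.
\]
From now on $n$ is so large that $g\ge J$. If $W$ is bounded and $\mathcal B_{b-1}$-measurable, then $\xi_b^0(W)$ is $\mathcal B_b$-measurable and has conditional mean zero given $\mathcal B_{b-1}$.

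\begin{lem}\label{L3}
There are finite $W^k\in\HH^{l\times d}$ with $Q(A(W^k))\to Q_*$.
\end{lem}

\noindent\textbf{Proof of Lemma \ref{L3}.}
$Q$ is continuous under convergence of $A_0^\top\eps_0$ in $L^2$ and of $A_0^\top D_0$ in $L^1$. By truncation, it is therefore enough to approximate a bounded $A$. Let $\omega=1+\|\eps_0\|^2+\|D_0\|$. Convergence of $A_0$ in $L^2(\omega\,dP)$ implies both of these convergences.

Suppose that an $\F_0$-measurable $f\in L^2(\omega\,dP)$ is orthogonal to $\langle w,\phi_0\rangle$ for all finite $w$. Lemma \ref{L2} with $\zeta=f\omega$ gives $fE(\omega\mid\F_0)=0$, so $f=0$. Hence these variables are dense among the $\F_0$-measurable elements of $L^2(\omega\,dP)$. Apply this to each entry of $A_0$.\qed

\begin{lem}\label{L4}
Let $\cT$ consist of $B$ consecutive integers. For $t\in\cT$, let $F_t$ be any bounded $\F_t$-measurable $l\times d$ matrix, and put $S=\sum_{t\in\cT}F_t^\top\eps_t$. Then there is $A\in\cA$ with
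\[
\Gamma(A)=\frac1B\sum_{t\in\cT}E(F_t^\top D_t)\quad\text{and}\quad\tr\Sigma(A)\le\frac{B+J-1}{B^2}\,E\|S\|^2.
\]
\end{lem}

\noindent\textbf{Proof of Lemma \ref{L4}.}
Put $A_s=B^{-1}\sum_{t\in\cT}F_t\circ\sT^{s-t}$. This process is bounded and stationary adapted, and the formula for $\Gamma(A)$ follows from stationarity. Moreover,
\[
\sum_{s=1}^mA_s^\top\eps_s=\frac1B\sum_{t\in\cT}\sum_{s=1}^m(F_t^\top\eps_t)\circ\sT^{s-t}=\frac1B\sum_{s=1}^mS\circ\sT^s+R_m,
\]
where $R_m$ consists of boundary terms and $\sup_m\|R_m\|_2<\infty$.

The sum $S$ is $\F_{\max\cT+J}$-measurable, and $E(S\mid\F_{\min\cT})=0$. So $S\circ\sT^s$ and $S\circ\sT^{s'}$ are orthogonal when $|s-s'|\ge L$, where $L=B+J-1$. Splitting into residue classes modulo $L$ gives
\[
\Big\|\sum_{s=1}^mS\circ\sT^s\Big\|_2\le L\lceil m/L\rceil^{1/2}\|S\|_2.
\]
Therefore $\tr\Sigma(A)=\lim_mm^{-1}\|\sum_{s=1}^mA_s^\top\eps_s\|_2^2\le LB^{-2}E\|S\|^2$.\qed

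\begin{lem}\label{L5}
Let $W$ be finite and $A=A(W)$. Uniformly in $b$, $E\|\xi_b^0(W)\|^2\to\tr\Sigma(A)$ and $\|\Gamma_b^0(W)-\Gamma(A)\|_2\to0$. Moreover,
\[
\frac1{\sqrt N}\sum_{b=1}^N\xi_b^0(W)\toD N(0,\Sigma(A)),\qquad\frac1N\sum_{b=1}^N\xi_b^0(W)\xi_b^0(W)^\top\toP\Sigma(A).
\]
\end{lem}

\noindent\textbf{Proof of Lemma \ref{L5}.}
The claim on $\Gamma_b^0$ is the $L^2$ ergodic theorem. Write $\xi_b^0=\xi_b^0(W)$ and $\eta_t=A_t^\top\eps_t$. Then
\[
E(\xi_b^0\xi_b^{0\top}\mid\mathcal B_{b-1})=E\Big(\frac1B\sum_{s,t\in\cT_b,\ |s-t|<J}\eta_s\eta_t^\top\,\Big|\,\mathcal B_{b-1}\Big).
\]
By the ergodic theorem and stationarity, this converges to $\Sigma(A)$ in $L^1$, uniformly in $b$. By Lemma \ref{L1}, $\|\xi_b^0\|_r\le C$, which gives Lyapunov's condition. The central limit theorem for martingale difference arrays now applies.

Finally, the entries of $\xi_b^0\xi_b^{0\top}-E(\xi_b^0\xi_b^{0\top}\mid\mathcal B_{b-1})$ are martingale differences bounded in $L^{r/2}$. Their averages tend to zero, since $E|\sum\zeta_b|^a\le2\sum E|\zeta_b|^a$ for martingale differences $\zeta_b$ and $1\le a\le2$ \citep{vBE}.\qed

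\begin{lem}\label{L6}
Replace $\widehat\theta_n$ by a nonrandom $\theta_n=\theta_0+O(n^{-1/2})$. Then $\max_bE\rho_b\to0$. For large $n$ there are random variables $K_b,\Delta_b\ge0$, with $\|K_b\|_{r/2}\le C$ and $\|\Delta_b\|_2\le Cn^{-c}$, such that for all $W$,
\begin{gather}
\cL_b(W)\le K_b(1+\|W\|)^2,\qquad\|\nabla\cL_b(W)\|\le K_b(1+\|W\|),\label{size}\\
\|\xi_b(W)-\xi_b^0(W)\|\le\Delta_b\|W\|,\qquad\|\Gamma_b(W)-\Gamma_b^0(W)\|\le(\Delta_b+\rho_b)\|W\|.\label{approx}
\end{gather}
\end{lem}

\noindent\textbf{Proof of Lemma \ref{L6}.}
Let $x_b=B^{-1/2}\sum_{t\in\cT_b}\phi_t\otimes h_t(\theta_n)$ and $y_b=B^{-1}\sum_{t\in\cT_b}\phi_t\otimes\widehat D_t$. Define $x_b^0$ and $y_b^0$ in the same way from $\eps_t$ and $D_t$. The entries of $\xi_b(W)$ and $\Gamma_b(W)$ are the inner products of the columns of $W$ with $x_b$ and with the columns of $y_b$. So \eqref{size} holds with $K_b=C(1+\|x_b\|^2+\|y_b\|^2+\rho_b)$, and \eqref{approx} reduces to bounds on $x_b-x_b^0$ and $y_b-y_b^0$. By Lemma \ref{L1} and $\|D_t\|\le M_t$, both $x_b^0$ and $y_b^0$ are bounded in $L^r$.

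Write $h_t(\theta_n)-\eps_t=m_t(\theta_n)+e_t(\theta_n)$. By \eqref{basic}, the first term contributes $O((B/n)^{1/2})$ in $L^r$ to $x_b-x_b^0$. By Lemma \ref{L1}, the second contributes $O(n^{-\delta/4})$ in $L^2$ and $O(1)$ in $L^r$.

In case (S), write $\widehat D_t-D_t=[\dot h_t(\theta_0)-D_t]+[\dot h_t(\theta_n)-\dot h_t(\theta_0)]$. By Lemma \ref{L1}, the first bracket contributes $O(B^{-1/2})$ in $L^r$ to $y_b-y_b^0$. The second contributes at most $\rho_b$, because $\|\theta_n-\theta_0\|\le B^{-1/2}$ for large $n$. Also, $\|\rho_b\|_r\le2\|H_0\|_r$, and $E\rho_b=E\rho_1\to0$ by dominated convergence.

In case (N), the $j$th column of $\widehat D_t-D_t$ is $B^{1/2}[e_t(\theta_n+B^{-1/2}\iota_j)-e_t(\theta_n)]$ plus a term of norm at most $CM_tB^{-\delta/2}$. By Lemma \ref{L1} and \eqref{basic}, $y_b-y_b^0$ is $O(B^{-\delta/4})$ in $L^2$ and $O(1)$ in $L^r$. Since $B\sim n^{1/2}$, the lemma follows.\qed

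\medskip
\noindent\textbf{Proof of Theorem \ref{thm2}.}
Take $W^k$ from Lemma \ref{L3}. Put $A^k=A(W^k)$, $\gamma_k=Q(A^k)-Q_*$ and $S_n^k=N^{-1/2}\sum_b\xi_b^0(W^k)$. Let $\Gamma_*$ and $\Sigma_*$ be the limits in the proof of Proposition \ref{prop1}. Write $\Eb$ for $N^{-1}\sum_{b=1}^NE$.

In Steps 1--3 we replace $\widehat\theta_n$ by a nonrandom $\theta_n=\theta_0+O(n^{-1/2})$. Then $W_b$ is $\mathcal B_{b-1}$-measurable, so $A_t(W_b)$ is $\F_t$-measurable for $t\in\cT_b$.

\smallskip
\emph{Step 1: an upper bound on the average loss.}
Let $\Phi_b$ be the objective in \eqref{ridge}, for $b\le N+1$. Since $\lambda\|W_b\|^2\le\Phi_b(0)\le dN$,
\begin{equation}\label{radius}
\|W_b\|^2\le d\log n.
\end{equation}
We have $\Phi_{b+1}(W_{b+1})\ge\Phi_b(W_b)+\cL_b(W_{b+1})$ and $\Phi_1(W_1)=0$. Summing over $b$ gives, for every $W$,
\begin{equation}\label{btl}
\sum_{b=1}^N\cL_b(W_{b+1})\le\Phi_{N+1}(W_{N+1})\le\lambda\|W\|^2+\sum_{b=1}^N\cL_b(W).
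\end{equation}
By the strong convexity of $\Phi_b$, the minimality of $W_{b+1}$, and the convexity of $\cL_b$,
\begin{align*}
\lambda\|W_{b+1}-W_b\|^2&\le\Phi_b(W_{b+1})-\Phi_b(W_b)\\
&\le\cL_b(W_b)-\cL_b(W_{b+1})\le\|\nabla\cL_b(W_b)\|\,\|W_{b+1}-W_b\|.
\end{align*}
So $\cL_b(W_b)-\cL_b(W_{b+1})$ is at most $\|\nabla\cL_b(W_b)\|^2/\lambda$. It is also at most $\cL_b(W_b)$. By \eqref{size} and \eqref{radius},
\[
\cL_b(W_b)-\cL_b(W_{b+1})\le C(\log n)\min(K_b,K_b^2/\lambda)\le C(\log n)\,\lambda^{1-r/2}K_b^{r/2}.
\]
The expectation of the right side tends to zero uniformly in $b$, because $r>2$. By Lemmas \ref{L5} and \ref{L6}, $\Eb\cL_b(W^k)\to Q(A^k)$. Use \eqref{btl} with $W=W^k$, note that $\lambda/N\to0$, and then let $k\to\infty$. This gives
\begin{equation}\label{upper}
\limsup_n\Eb\cL_b(W_b)\le Q_*.
\end{equation}
In particular,
\begin{equation}\label{rho}
\Eb(\rho_b\|W_b\|)\le(\Eb\rho_b)^{1/2}(\Eb\cL_b(W_b))^{1/2}\to0.
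\end{equation}
Together with \eqref{approx} and \eqref{radius}, this yields
\begin{equation}\label{replace}
\Eb\|\xi_b(W_b)-\xi_b^0(W_b)\|^2\to0,\qquad\Eb\|\Gamma_b(W_b)-\Gamma_b^0(W_b)\|\to0.
\end{equation}
For fixed $k$, the same holds with $W^k$ in place of $W_b$. By linearity it also holds for the midpoint $W_b'=(W_b+W^k)/2$.

\smallskip
\emph{Step 2: the fitted IVs are close to $A^k$.}
Let $\psi_b(W)=(\xi_b(W),\Gamma_b(W)-\Id)$. This map is affine and $\|\psi_b\|^2\le\cL_b$, so $\Eb\|\psi_b(W_b')\|^2$ is bounded in $n$. By Jensen's inequality and \eqref{replace},
\[
\Eb\|\psi_b(W_b')\|^2\ge\Eb\|\xi_b^0(W_b')\|^2+\|\Eb\Gamma_b^0(W_b')-\Id\|^2-o(1).
\]
Apply Lemma \ref{L4} in each block with $F_t=A_t(W_b')$, and let $A\in\cA$ be the average of the $N$ resulting IVs. Then $\Gamma(A)=\Eb\Gamma_b^0(W_b')$. By the convexity of $\tr\Sigma$,
\[
\tr\Sigma(A)\le\frac{B+J-1}B\,\Eb\|\xi_b^0(W_b')\|^2.
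\]
Since $Q(A)\ge Q_*$, we get $\liminf_n\Eb\|\psi_b(W_b')\|^2\ge Q_*$. The parallelogram law states that
\[
\|\psi_b(W_b)-\psi_b(W^k)\|^2=2\|\psi_b(W_b)\|^2+2\|\psi_b(W^k)\|^2-4\|\psi_b(W_b')\|^2.
\]
With \eqref{upper}, it gives
\begin{equation}\label{close}
\limsup_n\Eb\big\{\|\xi_b(W_b)-\xi_b(W^k)\|^2+\|\Gamma_b(W_b)-\Gamma_b(W^k)\|^2\big\}\le2\gamma_k.
\end{equation}
Combine \eqref{replace}, \eqref{close}, Lemma \ref{L5} and the Cauchy--Schwarz inequality, and let $k\to\infty$. We obtain
\begin{equation}\label{GS}
\widehat\Gamma\toP\Gamma_*,\qquad\widehat\Sigma\toP\Sigma_*.
\end{equation}
The variables $\xi_b^0(W_b)-\xi_b^0(W^k)$ are martingale differences with respect to $(\mathcal B_b)$. Hence, with $S_n=N^{-1/2}\sum_b\xi_b^0(W_b)$, \eqref{replace} and \eqref{close} also give
\begin{equation}\label{score}
\limsup_nE\|S_n-S_n^k\|^2\le2\gamma_k.
\end{equation}
In particular $S_n=O_p(1)$.

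\smallskip
\emph{Step 3: linearization.}
We claim that
\begin{equation}\label{lin}
\frac1{\sqrt{NB}}\sum_{b=1}^N\sum_{t\in\cT_b}A_t(W_b)^\top[h_t(\theta_n)-\eps_t]=\widehat\Gamma\sqrt{NB}\,(\theta_n-\theta_0)+o_p(1).
\end{equation}
In case (S), the mean value inequality bounds the error by $CN^{-1}\sum_b\rho_b\|W_b\|$, which is $o_p(1)$ by \eqref{rho}.

In case (N), $h_t(\theta_n)-\eps_t-D_t(\theta_n-\theta_0)$ equals $e_t(\theta_n)$ plus a term of norm at most $CM_tn^{-(1+\delta)/2}$. By Lemma \ref{L1}, \eqref{basic} and \eqref{radius}, these two terms contribute $O(n^{-\delta/4}\sqrt{\log n})$ in $L^2$. Also, $N^{-1}\sum_b\Gamma_b^0(W_b)=\widehat\Gamma+o_p(1)$ by \eqref{replace}. This proves \eqref{lin}.

Since $NB/n\to1$, \eqref{est}, \eqref{GS} and \eqref{lin} give $\sqrt n(\widetilde\theta_n-\theta_0)=-\Gamma_*^{-1}S_n+o_p(1)$. By \eqref{score}, for every $\epsilon>0$,
\begin{equation}\label{det}
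\limsup_nP\big(\|\sqrt n(\widetilde\theta_n-\theta_0)+\Gamma_*^{-1}S_n^k\|>\epsilon\big)\le8\|\Gamma_*^{-1}\|^2\gamma_k/\epsilon^2.
\end{equation}

\smallskip
\emph{Step 4: the random first step.}
For fixed $K$, the number of points of $\Theta_n$ within distance $Kn^{-1/2}$ of $\theta_0$ is bounded in $n$. Neither $S_n^k$ nor the bound in \eqref{det} depends on the sequence $\theta_n$. Take a union bound over these points, and let $n$, $k$ and $K$ tend to infinity in this order. Since $\widehat\theta_n$ is $\sqrt n$-consistent, \eqref{GS} holds for the actual procedure, and
\begin{equation}\label{final}
\lim_k\limsup_nP\big(\|\sqrt n(\widetilde\theta_n-\theta_0)+\Gamma_*^{-1}S_n^k\|>\epsilon\big)=0\quad\text{for all }\epsilon>0.
\end{equation}
By Lemma \ref{L5}, $S_n^k\toD N(0,\Sigma(A^k))$. Since $\Sigma(A^k)\to\Sigma_*$ and $V_*=\Gamma_*^{-1}\Sigma_*\Gamma_*^{-\top}$, the first two assertions follow from \eqref{final} and \eqref{GS}.

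Finally, suppose that $A^o$ exists. The $o(n)$ indices outside the blocks contribute $o(1)$ in $L^2$ to the right side of \eqref{linear}, by Lemma \ref{L1}. Sums over different blocks are orthogonal, so
\[
\lim_nE\Big\|\frac1{\sqrt n}\sum_{t=1}^nA_t^{o\top}\eps_t-\Gamma_*^{-1}S_n^k\Big\|^2=\tr\Sigma(A^o-A^k\Gamma_*^{-\top}).
\]
By \eqref{pyth}, this tends to zero as $k\to\infty$. Now \eqref{linear} follows from \eqref{final}.\qed

\medskip
\noindent\textbf{Proof of Theorem \ref{thm3}.}
We construct laws $P_k\in\mathcal P$ with groups $0,\dots,k$, and sample sizes $n_k$. Under $P_k$, each group has mean $a_k$ and variance one, and each normal component has standard deviation at least $s_k\in(0,1]$. Under $P_0$, let $G=0$ and $Z\sim N(0,1)$, with $a_0=0$ and $s_0=n_0=1$. We write $\TV$ for the total variation distance.

Given $P_{k-1}$, put $p_k=2^{-k}/(k^2n_{k-1})$. Let $R_k\in\mathcal P$ be the law that follows $P_{k-1}$ with probability $1-p_k$, and otherwise has $G=k$ and $Z\sim N(a_{k-1},\sigma_k^2)$. Under $R_k$ we have $V_*\le\sigma_k^2/p_k$. By the hypothesis on $\check\theta_n$, we can therefore fix $\sigma_k\in(0,1/2)$ so small that, for all large $n$,
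\begin{equation}\label{trust}
R_k^n\big(\sqrt n|\check\theta_n-a_{k-1}|>1\big)\le4^{-k}\exp(-k^2/s_{k-1}^2).
\end{equation}
Choose such an $n=n_k>n_{k-1}$ for which $\mu_k=k/\sqrt{n_k}$ is at most $2^{-k-1}s_{k-1}/n_{k-1}$. Let $\mathcal E_k$ be the event in \eqref{trust} for $n=n_k$. Put $a_k=a_{k-1}+\mu_k\le1/2$ and $s_k=\min(s_{k-1},\sigma_k)$.

Let $\overline R_k$ be obtained from $R_k$ by adding $\mu_k$ to $Z$ in the groups $G<k$. The likelihood ratio of $N(x+\mu,s^2)$ to $N(x,s^2)$ has second moment $\exp(\mu^2/s^2)$. By Jensen's inequality for mixtures, $\int(d\overline R_k/dR_k)^2dR_k\le\exp(\mu_k^2/s_{k-1}^2)$. The Cauchy--Schwarz inequality and \eqref{trust} then give $\overline R_k^{\,n_k}(\mathcal E_k)\le2^{-k}$.

Define $P_k$ from $\overline R_k$ by replacing the law of $Z$ in group $k$ with
\[
(1-\pi_k)N(a_{k-1},\sigma_k^2)+\pi_kN(a_{k-1}+\mu_k/\pi_k,\sigma_k^2),\qquad\pi_k=\frac{\mu_k^2}{1-\sigma_k^2+\mu_k^2}\le2\mu_k^2.
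\]
This mixture has mean $a_k$ and variance $\sigma_k^2+\mu_k^2(1-\pi_k)/\pi_k=1$, which completes the induction. Moreover,
\[
\TV(P_k^{n_k},\overline R_k^{\,n_k})\le n_kp_k\pi_k\le2^{1-k},\qquad\TV(P_k,P_{k-1})\le p_k+\frac{\mu_k}{s_{k-1}}\le\frac{2^{1-k}}{n_{k-1}}.
\]
So $P_k$ converges in total variation to a law $P$, and $\TV(P^{n_k},P_k^{n_k})\le2^{1-k}$.

Let $\theta_0=\lim_ka_k\in(0,1/2]$. After stage $j$, the conditional law of $Z$ in group $j$ is only translated, by a total of $\theta_0-a_j$. Hence $E(Z\mid G)=\theta_0$ and $\operatorname{Var}(Z\mid G)=1$ under $P$. The bounds above give $P^{n_k}(\mathcal E_k)\le5\cdot2^{-k}$. Outside $\mathcal E_k$, we have $\sqrt{n_k}(\theta_0-\check\theta_{n_k})\ge\sqrt{n_k}\,\mu_k-1=k-1$.\qed

\end{document}
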